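# Noise-level-robust sampling and log-partition estimation at the minimax rate in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Holzmüller and Bach asked whether smooth non-log-concave densities can be sampled and normalised at the optimal rate $\|f\|_{C^m}n^{-m/d}$ in time $n^{O(1)}$, with an exponent independent of $m$ and $d$. We show that they can. Our algorithm runs in time $O_\varepsilon(d+n^{1+\varepsilon})$ and knows neither $m$ nor $\|f\|_{C^m}$. As in Laplace-based Monte Carlo, the reference measure is the exponential of a polynomial approximating the log-density. We prove that such measures can be normalised and sampled in time polynomial in $(\text{degree})^d$ and in the logarithm of the inverse temperature, with no convexity or nondegeneracy assumption. This also gives a singly exponential algorithm for the volume of a semi-algebraic set.

## 1. Introduction

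### 1.1 The problem and previous results

For a bounded measurable $f:[0,1]^d\to\mathbb R$, let
$$L_f=\log\int_{[0,1]^d}e^{f(x)}\,dx,\qquad P_f(dx)=e^{f(x)-L_f}\,dx.$$
Write $\|f\|_{C^m}=\max_{|\alpha|\le m}\|\partial^\alpha f\|_\infty$. In Bayesian inference this norm grows like the sample size or the inverse noise level, so the dependence on it matters. We measure sampling error by $D_{\log}(P,P')=\|\log(dP/dP')\|_\infty$, which dominates the total variation distance and the Kullback–Leibler divergence.

Holzmüller and Bach [2] consider the class $\|f\|_{C^m}\le B$. They prove that, with $n$ deterministically chosen evaluations, the minimax error for both $L_f$ and $P_f$ is $\Theta_{m,d}(Bn^{-m/d})$. They ask for an algorithm with three properties [2, §1]:

1. Its rate is close to this one.
2. Its running time is $O(n^c)$ with $c$ independent of $m$ and $d$, is polynomial in $m$ and $d$, and does not depend on $\|f\|$.
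3. It does not need to know $m$ or $\|f\|$.

The best previous results are as follows.

* **Smooth potentials.** The optimal rate is attained in [2] in time $O(n^m)$. The fixed-exponent algorithms analysed there miss it. Marteau-Ferey, Bach and Rudi [3] obtain a similar rate in $n$ without controlling the dependence on $B$. Near-optimal rates in polynomial time were known in the zero-temperature limit, that is, for optimisation [4].
* **Laplace-based methods.** Schillings, Sprungk and Wacker [1] show that using the Laplace approximation as reference measure makes Monte Carlo methods robust to the noise level. Recent extensions cover several modes [5] and high dimension [6]. These results need known, nondegenerate modes.
* **Polynomial data.** Differential equations have been used to compute normalising constants [7], periods [8] and volumes [9, 10]. For a *fixed* semi-algebraic set, Lairez, Mezzarobba and Safey El Din [9] compute the volume in time quasi-linear in the number of digits. They leave the dependence on the set open. For $r$ polynomials of degree $k$, they bound only the algebraic subroutines, by $(rk)^{O(d^2)}$ arithmetic operations, assuming a conjecture of Dimca.

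### 1.2 New results

Theorem 1 uses the real-number model: arithmetic, comparisons, $\exp$, $\log$, $\cos$, uniform random draws and evaluations of $f$ have unit cost. Theorems 2 and 3 count bit operations. Constants in $O(\cdot)$ are absolute unless indicated otherwise.

**Theorem 1.** For every $\varepsilon\in(0,1]$ there are an integer $a=O(1/\varepsilon)$ and an algorithm with the following properties. Its input is $d$, $n$ and an oracle for $f$. It evaluates $f$ at no more than $n$ predetermined points and uses $O_\varepsilon(d+n^{1+\varepsilon})$ operations. It returns a number $\tilde L$ and a distribution $\tilde P$ such that, simultaneously for all $m\ge1$ with $f\in C^m$,
$$|\tilde L-L_f|\le 3E_m,\qquad D_{\log}(\tilde P,P_f)\le5E_m,\qquad E_m:=3^d(18dm)^{am}\,\|f\|_{C^m}\,n^{-m/d}.$$
Drawing from $\tilde P$, or evaluating its density, takes $O_\varepsilon(d+n^\varepsilon)$ operations.

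This gives all three properties, with exactly the minimax rate. It rests on the following result.

**Theorem 2.** Let $p\in\mathbb Q[x_1,\dots,x_d]$ have degree at most $k$, where $k\ge2$, and coefficients of bit size at most $\tau$.

(a) $L_p$ can be computed deterministically to within $2^{-b}$ in time $(k^d+\tau+b)^{O(1)}$.

(b) In the same expected time one can draw a dyadic cube such that a uniform point of that cube has law $\tilde P$ with $D_{\log}(\tilde P,P_p)\le2^{-b}$.

Thus the cost for $e^{\beta p}$ is polynomial in $\log\beta$.

**Theorem 3.** Let $S\subset\mathbb R^d$ be defined by a Boolean formula of length $F$ in the signs of $r$ rational polynomials of degree at most $k$, where $k\geq 2$, and bit size at most $\tau$. Then $\operatorname{vol}(S\cap[-2^\tau,2^\tau]^d)$ can be computed deterministically to within $2^{-b}$ in time $((rk)^d+F+\tau+b)^{O(1)}$.

To my knowledge, these are the first bounds for these problems that are singly exponential in $d$ and polynomial in both $\tau$ and $b$. The exponents are not optimised, and I make no claim of practical efficiency.

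### 1.3 Method and credit

The goal of noise-level robustness comes from [1], and our set-up resembles the one used there. One replaces the log-density by a polynomial and uses its exponential as the reference measure. The importance weights then depend on the approximation error, and not on how concentrated the target is. Surrogate log-densities are also used in [2]. In [1] the polynomial is quadratic, so the reference measure is Gaussian and is tractable at every noise level. Theorem 2 makes every degree tractable.

To prove it, we deform the integral to an explicit one and follow a Picard–Fuchs equation along the deformation. This method goes back to Dwork. Lauder [11] used it $p$-adically and Sertöz [8] used it over $\mathbb C$. See [12] for computing the equation and [13] for its numerical continuation.

The difficulty is stability. The equation can have coefficients of size $2^\tau$, so Grönwall's inequality gives only a doubly exponential bound on its solutions. The main new step is Proposition 5, which gives a singly exponential bound by means of Hodge theory.

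## 2. Rational integrals over a sphere

**Theorem 4.** Let $s\ge4$, let $K\ge4$ be even, and let $1\le j\le s$. Let $Q,A\in\mathbb Q(i)[y_1,\dots,y_s]$ be homogeneous of degrees $K$ and $jK-s$, with coefficients of bit size at most $\tau$. Assume $\operatorname{Re}Q\ge2^{-\tau}$ on the real unit sphere $\mathbb S^{s-1}$. Then $\int_{\mathbb S^{s-1}}A/Q^j$ can be computed to within $2^{-b}$ in time $\ell^{O(1)}$, where $\ell=K^s+\tau+b$.

Call a quantity *moderate* if its absolute value is at most $2^{\ell^{O(1)}}$. Call an element of $\mathbb Q(i)$ *short* if its bit size is $\ell^{O(1)}$. A nonzero short number has a moderate inverse.

There are $\binom{sK}{s}\le \ell^2$ monomials of degree at most $sK-s$. Hence all matrices below have size $\ell^{O(1)}$. We use the standard fact that determinants and adjugates over $\mathbb Q(i)[t]$ are computable in polynomial time.

### 2.1 Classical facts

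Let $X=\{Q=0\}\subset\mathbb P^{s-1}(\mathbb C)$ be smooth of degree $K$, and let $w=s-2$ be its dimension. Put
$$\Omega=\sum_l(-1)^{l-1}y_l\,dy_1\wedge\dots\wedge\widehat{dy_l}\wedge\dots\wedge dy_s .$$
On $\mathbb S^{s-1}$ this form is the surface measure.

Let $H$ be the primitive part of $H^w(X,\mathbb C)$, with Hodge filtration $F^\bullet$. The residue map $\operatorname{Res}:H^{s-1}(\mathbb P^{s-1}\setminus X)\to H$ is $(2\pi i)^{-1}$ times integration over the circle fibres of the boundary of a tubular neighbourhood of $X$. In families it commutes with the Gauss–Manin connection $\nabla$. Let $\mathcal R=\mathbb C[y]/(\partial_1Q,\dots,\partial_sQ)$. The dimensions of its graded pieces depend only on $s$ and $K$.

**(F1) Griffiths** [14, 15]. The map $A\mapsto\operatorname{Res}(A\Omega/Q^j)$ takes values in $F^{s-1-j}$ and induces an isomorphism $\mathcal R_{jK-s}\cong F^{s-1-j}/F^{s-j}$. For $j\ge2$, modulo exact forms,
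$$\frac{(\sum_l B_l\,\partial_lQ)\,\Omega}{Q^j}\equiv\frac1{j-1}\,\frac{(\sum_l\partial_lB_l)\,\Omega}{Q^{j-1}}.\tag{1}$$

**(F2) Carlson–Griffiths** [16]. The number $\int_X\operatorname{Res}(A\Omega/Q^j)\wedge\operatorname{Res}(A'\Omega/Q^{j'})$ vanishes if $j+j'<s$. If $j+j'=s$, it equals
$$\pm\frac{(2\pi i)^wK}{(j-1)!\,(j'-1)!}\,\varrho(AA').$$
Here $\varrho$ is the Grothendieck residue: the linear form on the line $\mathcal R_{s(K-2)}$ with $\varrho(\det\operatorname{Hess}Q)=(K-1)^s$.

**(F3) The Hodge metric** [15, 17]. The pairing $\int_X\xi\wedge\xi'$ is nondegenerate on $H$. The Hodge norm $\|\xi\|$ is the least $L^2$ norm of a closed form representing $\xi$, for the Fubini–Study metric. In particular $|\int_X\xi\wedge\xi'|\le\|\xi\|\|\xi'\|$.

In a smooth family over a disc with coordinate $z$, one has $\nabla=D+\varphi\,dz+\varphi^*d\bar z$. The connection $D$ is unitary and preserves the orthogonal decomposition $H=\bigoplus H^{p,q}$, and $\varphi$ maps $H^{p,q}$ to $H^{p-1,q+1}$. Flatness of $\nabla$ gives
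$$D_{\bar z}\varphi=0,\qquad[D_z,D_{\bar z}]=-[\varphi,\varphi^*].\tag{2}$$

### 2.2 The differential equation

Return to the data of Theorem 4. The hypersurface $\{Q=0\}$ may be singular. Put
$$Q_0=\sum_l y_l^K,\qquad Q_t=(1-t)Q_0+tQ,\qquad X_t=\{Q_t=0\}.$$
Call a monomial $y^\alpha$ *reduced* if all $\alpha_l\le K-2$. Let $\mathcal B$ be the set of reduced exponents $\alpha$ for which $j(\alpha):=(|\alpha|+s)/K$ is an integer. Then $1\le j(\alpha)\le s-1$, and $N:=|\mathcal B|\le K^s$. Set
$$\omega_\alpha(t)=y^\alpha\Omega/Q_t^{j(\alpha)}.$$

Define a degree-preserving linear map $T_t$ as follows. It fixes the reduced monomials. For any other monomial, take the first $l$ with $\alpha_l\ge K-1$ and put
$$T_t\,y^\alpha=y^\alpha y_l^{1-K}\,\partial_lQ_t/K.$$
Then $T_0$ is the identity. Let $\Delta(t)$ be the product of the determinants of $T_t$ in the nonnegative degrees among $K-s,\,2K-s,\dots,\,sK-s$. This polynomial has degree $\ell^{O(1)}$ and short coefficients, and $\Delta(0)=1$.

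Suppose $\Delta(t)\ne0$. By applying $T_t^{-1}$, we can write any form $A$ of one of these degrees as
$$A=A_0+\sum_lB_l\,\partial_lQ_t,\tag{3}$$
where $A_0$ is a combination of reduced monomials.

No monomial of degree $s(K-1)$ is reduced. So every $y_l^{s(K-1)}$ lies in the Jacobian ideal, and $X_t$ is smooth. By (3), the reduced monomials span $\mathcal R$ in each of the degrees above. They form a basis, because they do so at $t=0$ and the dimensions are constant. By (F1), the classes $\xi_\alpha(t)=\operatorname{Res}\omega_\alpha(t)$, for $\alpha\in\mathcal B$, form a basis of the primitive cohomology of $X_t$.

Applying (3) and (1) alternately gives, for $j\le s$,
$$A\Omega/Q_t^j\equiv\sum_{\alpha}c_\alpha(t)\,\omega_\alpha(t).\tag{4}$$
This uses $T_t^{-1}$ at most once in each degree. Hence each $\Delta c_\alpha$ is a polynomial, computable in time $\ell^{O(1)}$.

Apply (4) to $\partial_t\omega_\alpha=-j(\alpha)\,y^\alpha(Q-Q_0)\Omega/Q_t^{j(\alpha)+1}$. We obtain a matrix $M(t)$ such that $\Delta M$ is polynomial and
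$$\partial_t\omega_\alpha\equiv\sum_\beta M_{\alpha\beta}\,\omega_\beta,\qquad \nabla_{\partial_t}\xi_\alpha=\sum_\beta M_{\alpha\beta}\,\xi_\beta.\tag{5}$$

### 2.3 Stability

**Proposition 5.** Let $t_0$ be short with $|t_0|\le2$. Let $0<\rho\le1$, with $1/\rho$ moderate. Suppose that $\Delta$ has no zero in $|t-t_0|<2\rho$. Then the solution of $U'=MU$, $U(t_0)=I$, is moderate on $|t-t_0|\le\rho$.

We prove three lemmas under these hypotheses. The first is a form of the classical Schwarz lemma for period maps [17, 18]. We include its proof because we need an explicit constant.

**Lemma 6.** If $\nabla v=0$, then $\|v(t)\|\le e^{2w\sqrt N}\|v(t_0)\|$ for $|t-t_0|\le\rho$.

*Proof.* Let $z=t-t_0$, write $|\cdot|$ for the Hilbert–Schmidt norm, and put $u=|\varphi|^2$. By (2), $D_{\bar z}D_z\varphi=[[\varphi,\varphi^*],\varphi]$. Therefore
$$\partial_z u=\langle D_z\varphi,\varphi\rangle,\qquad\partial_{\bar z}\partial_zu=|D_z\varphi|^2+|[\varphi,\varphi^*]|^2.$$
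Where $u>0$, Cauchy–Schwarz gives $\partial_{\bar z}\partial_z\log u\ge|[\varphi,\varphi^*]|^2/u$.

Let $G$ act as multiplication by $p$ on $H^{p,q}$. Then $[G,\varphi]=-\varphi$ and $|G|\le c:=w\sqrt N$. Hence
$$u=|\operatorname{tr}(G[\varphi,\varphi^*])|\le c\,|[\varphi,\varphi^*]|,$$
and so $\partial_{\bar z}\partial_z\log u\ge u/c^2$.

Let $R<2\rho$. On $|z|\le R$, the function $u\cdot(R^2-|z|^2)^2$ either vanishes identically or has a positive interior maximum. At such a maximum,
$$\partial_{\bar z}\partial_z\log u\le \frac{2R^2}{(R^2-|z|^2)^2}.$$
So the function is everywhere at most $2c^2R^2$. Letting $R\to2\rho$ gives $|\varphi|\le c/\rho$ for $|z|\le\rho$.

Finally, $D$ is unitary and $Dv=-(\varphi\,dz+\varphi^*d\bar z)v$. Thus $|d\log\|v\||\le2|\varphi|\,|dz|$. Integrate along a radius. ∎

**Lemma 7.** The norms $\|\xi_\alpha(t)\|$ are moderate for $|t-t_0|\le\rho$.

*Proof.* We have $\Delta(t)=\prod(1-t/\zeta)$, the product being over the zeros $\zeta$ of $\Delta$. Since $|\zeta-t|\ge\rho$ and $|t|\le3$, each factor has modulus at least $\rho/4$. So $1/\Delta(t)$ and the entries of $T_t^{-1}$ are moderate.

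Apply (3) to the monomials $y_l^{s(K-1)}$. A unit vector in $\mathbb C^s$ has a coordinate of modulus at least $s^{-1/2}$. It follows that
$$|\operatorname{grad}Q_t(y)|\ge\gamma\qquad(y\in\mathbb C^s,\ |y|=1),$$
for some $\gamma\le1$ with $1/\gamma$ moderate. Let $C\ge1$ be a moderate bound for the operator norm of $\operatorname{Hess}Q_t$ on $|y|\le2$. Put $\epsilon=\gamma/C$.

On $\hat X=\{y:|y|=1,\ Q_t(y)=0\}$, define
$$\nu(y)=\frac{\overline{\operatorname{grad}Q_t(y)}}{|\operatorname{grad}Q_t(y)|},\qquad\Psi(y,\zeta)=y+\zeta\,\nu(y)\quad(|\zeta|\le\epsilon).$$
Euler's identity gives $\nu(y)\perp y$. Taylor's formula gives
$$|Q_t(\Psi(y,\zeta))|\ge\gamma|\zeta|-C|\zeta|^2/2\ge\gamma|\zeta|/2.\tag{6}$$

For $|\lambda|=1$ we have $\Psi(\lambda y,\lambda^K\zeta)=\lambda\Psi(y,\zeta)$. Hence $\Psi$ descends to a map from a disc bundle over $X_t$ to $\mathbb P^{s-1}$. Near the zero section this map is a tubular neighbourhood. By (6), its restrictions to the circle bundles of radii in $(0,\epsilon]$ are homotopic in the complement of $X_t$. Therefore $\xi_\alpha(t)$ is represented by $(2\pi i)^{-1}$ times the fibre integral of $\Psi^*\omega_\alpha(t)$ over $|\zeta|=\epsilon$.

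Unit tangent vectors of $X_t$ lift to horizontal unit vectors on $\hat X$. Since $\|d\nu\|\le C/\gamma$, their images under $d\Psi$ have length at most $2$. Also $|\Psi|\le2$, and $|Q_t\circ\Psi|\ge\gamma\epsilon/2$ on the circle bundle. So this representative is pointwise moderate. Since $\operatorname{vol}X_t=K\pi^w/w!$, its $L^2$ norm is moderate. Now apply (F3). ∎

**Lemma 8.** The matrix $S_{\alpha\beta}=\int_{X_{t_0}}\xi_\alpha(t_0)\wedge\xi_\beta(t_0)$ has a moderate inverse.

*Proof.* By (F3) and Lemma 7, $S$ is invertible and has moderate entries.

Group the indices according to $j(\alpha)$. The groups $j$ and $s-j$ have equal size, by the symmetry $\alpha_l\mapsto K-2-\alpha_l$. By (F2), $S$ is block anti-triangular. Its determinant is therefore, up to sign, the product of the determinants of the blocks with $j+j'=s$.

The values of $\varrho$ on monomials are the unique solution of a linear system. This system says that $\varrho$ vanishes on the Jacobian ideal and takes the value $(K-1)^s$ on the Hessian determinant. It has size $\ell^{O(1)}$, and its coefficients are short because $t_0$ is short. So the values of $\varrho$ are short.

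By (F2), $\det S$ is thus $(2\pi i)^{wN}$ times a nonzero short number. Cramer's rule finishes the proof. ∎

*Proof of Proposition 5.* Let $v_\beta$ be the flat section with $v_\beta(t_0)=\xi_\beta(t_0)$, and put
$$W_{\alpha\beta}(t)=\int_{X_t}\xi_\alpha(t)\wedge v_\beta(t).$$
By (5), $W'=MW$. Also $W(t_0)=S$, so $U=WS^{-1}$. Lemmas 6 and 7 show that $W$ is moderate, and Lemma 8 shows that $S^{-1}$ is moderate. ∎

### 2.4 Proof of Theorem 4

Put
$$Y_\alpha(t)=\int_{\mathbb S^{s-1}}\omega_\alpha(t),\qquad \mathcal I(t)=\int_{\mathbb S^{s-1}}A/Q_t^j.$$
We want $\mathcal I(1)$.

For $t\in[0,1]$ we have $\operatorname{Re}Q_t\ge\min(2^{-\tau},s^{1-K/2})$ on the sphere. Half of this bound persists on a rectangle $0\le\operatorname{Re}t\le1$, $|\operatorname{Im}t|\le\eta_0$, where $\eta_0\le1$ is positive and short. On this rectangle $Y$ and $\mathcal I$ are holomorphic, and $\mathcal I'$ is moderate. By (4), (5) and Stokes' theorem,
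$$Y'=MY,\qquad \mathcal I=\sum_\alpha c_\alpha Y_\alpha.$$
Decrease $\eta_0$, keeping it short, so that $|\mathcal I(1+i\theta)-\mathcal I(1)|\le2^{-b-1}$ for $|\theta|\le\eta_0$.

**Initial values.** Integration in polar coordinates gives
$$Y_\alpha(0)=\frac K{(j(\alpha)-1)!}\prod_l\int_{\mathbb R}y^{\alpha_l}e^{-y^K}dy.$$
Each integral is $0$ or $\frac2K\Gamma(\frac{\alpha_l+1}K)$. These numbers are moderate. They can be computed to $\ell^{O(1)}$ digits in polynomial time, by truncating Euler's integral and expanding the exponential.

**A path avoiding the zeros of $\Delta$.** Since $\Delta(0)=1$, all zeros have modulus at least some short $r_0\in(0,1]$. Put
$$\eta=\frac{\eta_0}{1+\deg\Delta},\qquad\delta_0=\frac{r_0\eta}{10}.$$
Consider the segments $[0,1+ih\eta]$ for $h=0,\dots,\deg\Delta$.

No zero lies within $\delta_0$ of two of them. Indeed, suppose a zero is within $\delta_0$ of both $x(1+ih\eta)$ and $x'(1+ih'\eta)$, where $h\ne h'$. Then $x\ge r_0/2$. Comparing real and imaginary parts gives $x\eta\le4\delta_0$, a contradiction.

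So some segment stays at distance at least $\delta_0$ from all zeros. We approximate the zeros to within $\delta_0/100$, which takes polynomial time [19]. This lets us select one of the segments, $[0,t_*]$, at distance at least $\delta_0/2$ from all zeros.

Let $\delta(t)$ be the minimum of $1$ and the distance from $t$ to the zeros. Start at $t_0=0$. Given $t_l$, choose a power of two $\rho_l\in[\delta(t_l)/8,\delta(t_l)/2]$ and set $t_{l+1}=t_l+\rho_lt_*/4$. Shorten the last step so that it ends at $t_J=t_*$. All $t_l$ are short, and $|t_{l+1}-t_l|\le\rho_l/2$.

The function $\delta$ is 1-Lipschitz. Hence each full step contributes at least an absolute constant to
$$\int_{[0,t_*]}\frac{|dt|}{\delta(t)}=O\big((1+\deg\Delta)\log(2/\delta_0)\big).$$
Therefore $J=\ell^{O(1)}$.

**Continuation.** Let $U_l$ solve $U_l'=MU_l$ with $U_l(t_l)=I$. By Proposition 5 there is a moderate $\Lambda\ge1$ with $\|U_l\|\le\Lambda$ on $|t-t_l|\le\rho_l$, for all $l$. By Cauchy's estimates, the first $R$ Taylor terms give $U_l(t_{l+1})$ to within $\Lambda2^{1-R}$.

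We compute these terms exactly from the equation $\Delta U_l'=(\Delta M)U_l$. Expand $\Delta$ and $\Delta M$ at $t_l$ and clear denominators. Let $\Delta_0\ne0$ be the resulting constant term of $\Delta$. By induction, $h!\,\Delta_0^h$ times the $h$-th Taylor coefficient of $U_l$ has Gaussian integer entries. That coefficient has norm at most $\Lambda\rho_l^{-h}$. So the cost is $(\ell+R)^{O(1)}$.

Finally,
$$Y(t_*)=U_{J-1}(t_J)\cdots U_0(t_1)\,Y(0).$$
Truncating all the factors changes the matrix product by at most $J(2\Lambda)^J2^{1-R}$. The numbers $J(2\Lambda)^J$, $c_\alpha(t_*)$ and $Y_\alpha(0)$ are moderate. Hence $R=\ell^{O(1)}$ terms and $\ell^{O(1)}$ digits of $Y(0)$ give $\mathcal I(t_*)$ to within $2^{-b-1}$. ∎

## 3. Polynomial potentials: proof of Theorem 2

In this section, "short" and "moderate" refer to $\ell=k^d+\tau+b$.

### 3.1 The partition function

**Step 1: remove the maximum.** The inequality $\max_{[0,1]^d}p\ge c$ holds exactly when
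$$(p(x)-c-z_0^2)^2+\sum_{l=1}^d\big(x_l(1-x_l)-z_l^2\big)^2=0$$
has a real solution. Real solvability of one equation of degree $2k$ in $2d+1$ variables is decidable in time polynomial in $k^d$ and the bit size [20]. By bisection we find a short $c$ with $\max p\le c\le\max p+1$.

Put $u=c-p$, so that $u\ge0$ on the cube. Let $\Lambda\ge1$ be a moderate Lipschitz constant of $u$ for the maximum norm. Then $u\le2$ on some subcube of side $1/\Lambda$. Hence
$$Z:=\int_{[0,1]^d}e^{-u}\,dx\ge e^{-2}\Lambda^{-d}.$$
Since $L_p=c+\log Z$, it suffices to compute $Z$ with absolute error $2^{-\ell^{O(1)}}$.

**Step 2: a rational transform.** Define
$$G(z)=\int_{[0,1]^d}\frac{dx}{(z-u(x))^{d+1}}.$$
We claim that, for short non-real $z$, one can compute $G(z)$ to $\ell^{O(1)}$ digits in time $\ell^{O(1)}$.

Let $\mathcal T=\{x\ge0:\sum x_l\le1\}$. Expand $\prod_l(\mathbf 1_{x_l\ge0}-\mathbf 1_{x_l\ge1})$ and multiply by the indicator of $\sum x_l\le d+1$. This gives, almost everywhere,
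$$\mathbf 1_{[0,1]^d}=\sum_{v\in\{0,1\}^d}(-1)^{|v|}\,\mathbf 1_{v+a_v\mathcal T},\qquad a_v=d+1-|v|,$$
where $|v|=\sum v_l$. The map
$$\bar x(y)=(y_1^2+y_2^2,\ \dots,\ y_{2d-1}^2+y_{2d}^2)/|y|^2$$
sends the uniform law on $\mathbb S^{2d+1}$ to the uniform law on $\mathcal T$.

With $\kappa=-i\operatorname{sign}(\operatorname{Im}z)$, put
$$Q_v(y)=\kappa\,|y|^{2k}\big(z-u(v+a_v\bar x(y))\big).$$
This is a form of degree $2k$ with short coefficients, and $\operatorname{Re}Q_v=|\operatorname{Im}z|$ on the sphere. Moreover,
$$G(z)=\frac{\kappa^{d+1}}{2\pi^{d+1}}\sum_v(-1)^{|v|}a_v^d\int_{\mathbb S^{2d+1}}\frac{|y|^{2(k-1)(d+1)}}{Q_v^{d+1}}.$$
Apply Theorem 4 with $s=2d+2$, $K=2k$ and $j=d+1$. Since $K^s\le k^{8d}$, the claim follows.

**Step 3: invert the transform.** Let $\Gamma$ be the positively oriented boundary of the half-strip $\{\operatorname{Re}z\ge-1,\ |\operatorname{Im}z|\le1\}$. Cauchy's formula and Fubini's theorem give
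$$Z=\frac{(-1)^dd!}{2\pi i}\int_\Gamma e^{-z}G(z)\,dz.$$
Within distance $1/2$ of $\Gamma$, the integrand is holomorphic and bounded by $2^{d+1}e^{-\operatorname{Re}z}$.

Truncate $\Gamma$ at $\operatorname{Re}z=R$, where $R$ is an integer, and cut it into $O(R)$ segments of length $1/8$. On each segment, interpolate the integrand at $R$ equally spaced nodes. Hermite's remainder formula, on the circle of radius $1/2$ about the midpoint, bounds the interpolation error by $O(2^d(2/7)^R)$. So $R=\ell^{O(1)}$ suffices.

The nodes and quadrature weights are short. Hence $\ell^{O(1)}$ digits of the integrand at each node suffice, and Step 2 supplies them. The only real node is $-1$. There we use the value at $-1+i2^{-\ell^{O(1)}}$, which is accurate enough by Cauchy's derivative estimate. This proves Theorem 2(a). ∎

### 3.2 Sampling

We use the standard reduction from sampling to integration. Partition $[0,1]^d$ into congruent cubes, which form level 1. Obtain levels $2,\dots,H$ by repeatedly splitting each cube into $2^d$ congruent children.

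**Lemma 9.** Suppose that each of these cubes $C$ is assigned a number $\lambda(C)$ with
$$\Big|\lambda(C)-\log\Big(\frac1{\operatorname{vol}C}\int_Ce^g\Big)\Big|\le\delta.$$
Suppose also that $g$ oscillates by at most $\delta$ on each cube of level $H$. Descend from $[0,1]^d$, choosing each child $C$ with probability proportional to $e^{\lambda(C)}$, and output a uniform point of the last cube. Then the output law $\tilde P$ satisfies $D_{\log}(\tilde P,P_g)\le(2H+1)\delta$.

*Proof.* Each of the $H$ transition probabilities is within a factor $e^{\pm2\delta}$ of the corresponding conditional probability under $P_g$. On the last cube, the uniform density is within a factor $e^{\pm\delta}$ of the conditional density. Multiply these bounds. ∎

For Theorem 2(b), use dyadic cubes and $\delta=2^{-b}/(2H+1)$. Since $p$ has a moderate Lipschitz constant, some $H=\ell^{O(1)}$ satisfies the oscillation condition. A descent needs $2^dH$ of the numbers $\lambda(C)$. Each is supplied by part (a), after rescaling $C$ to the unit cube.

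To choose a child exactly, first subtract the largest $\lambda(C)$ among the children. Then compare successive digits of a uniform random number with the cumulative probabilities. The probability that $h$ digits do not suffice is $O(2^{d-h})$, so the expected cost is $\ell^{O(1)}$. ∎

## 4. Smooth potentials: proof of Theorem 1

### 4.1 Removing the dependence on scale

**Lemma 10.** Let $h$ be a real polynomial of degree at most $k$, where $k\ge2$, with $|h|\le1$ on $[0,1]^d$. For every $V>0$, the number $L_{Vh}$ can be computed to within $V2^{-b}$ in $(k^d+b)^{O(1)}$ real operations. This bound does not depend on $V$.

*Proof.* By Markov's inequality, $h$ has Lipschitz constant $\Lambda=2dk^2$ for the maximum norm. Iterating the inequality bounds its coefficients by $(2k^2)^k$.

Put $\phi(\beta)=L_{\beta h}/\beta$. Jensen's inequality and Hoeffding's lemma give
$$0\le\phi(\beta)-\textstyle\int h\le\beta/2.$$
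For $\beta\ge1$, integrating over a subcube of side $1/(\Lambda\beta)$ containing a maximiser gives
$$0\le\max h-\phi(\beta)\le\frac{1+d\log(\Lambda\beta)}\beta.$$
So there is an integer $T=O(b+\log(dk))$ such that $\phi$ varies by at most $2^{-b-1}$ on each of $(0,2^{-T}]$ and $[2^T,\infty)$.

Let $\beta$ be the point of $[2^{-T},2^T]$ nearest to $V$. Round the coefficients of $\beta h$, by bisection, to get a rational polynomial $p$ with $\|p-\beta h\|_\infty\le2^{-T-b-2}$. Its bit size is $(k^d+b)^{O(1)}$.

Compute $L_p$ to within $2^{-T-b-2}$ by Theorem 2(a), and multiply the result by $V/\beta$. Since $|L_p-L_{\beta h}|\le\|p-\beta h\|_\infty$, the error is at most
$$V|\phi(V)-\phi(\beta)|+V2^{-b-1}\le V2^{-b}.\qquad∎$$

### 4.2 The reference measure

We use the discrete de la Vallée Poussin operator. For $r\ge1$, let $F_r(\theta)=\sum_{|j|<r}(1-|j|/r)e^{ij\theta}$ be the Fejér kernel, which is nonnegative. Put $\theta_l=2\pi l/(3r)$ and $x(\theta)=(1+\cos\theta)/2$. For $\psi\in C[0,1]$, define
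$$(\mathcal V\psi)(x(\theta))=\frac1{3r}\sum_{l=0}^{3r-1}\psi(x(\theta_l))\,(2F_{2r}-F_r)(\theta-\theta_l).$$
The right side is an even trigonometric polynomial. So $\mathcal V\psi$ is a polynomial in $x$ of degree less than $2r$.

The $3r$-point rule is exact for trigonometric polynomials of degree less than $3r$. Hence $\|\mathcal V\|\le3$, and $\mathcal V$ reproduces polynomials of degree at most $r$.

For $m\le r$, Jackson's theorem [21] bounds the error of best approximation of degree $r$ on $[0,1]$ by
$$\frac{(\pi/4)^m\,\|\psi^{(m)}\|_\infty}{(r+1)r\cdots(r-m+2)}\le(3/r)^m\|\psi^{(m)}\|_\infty.$$
Therefore $\|\psi-\mathcal V\psi\|_\infty\le4(3/r)^m\|\psi^{(m)}\|_\infty$. The tensor product $\mathcal V^{\otimes d}$ has norm at most $3^d$. Telescoping over the coordinates gives, for $\psi\in C^m([0,1]^d)$,
$$\|\psi-\mathcal V^{\otimes d}\psi\|_\infty\le2\cdot3^d(3/r)^m\max_l\|\partial_l^m\psi\|_\infty\qquad(m\le r).\tag{7}$$

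Let $a\ge1$ be an integer, to be fixed below, and set
$$\nu=n^{1/d},\qquad r=\big\lfloor\nu^{1/a}/(3d)\big\rfloor.$$
If $r=0$, put $g=0$ and $V=0$.

If $r\ge1$, put $q=\lfloor\nu/(3r)\rfloor\ge1$ and divide the cube into $q^d$ congruent cells. Define $g$ by applying the rescaled operator $\mathcal V^{\otimes d}$ to $f$ on each cell. This uses at most $(3rq)^d\le n$ evaluations. On each cell, $g$ has degree at most $k:=2rd$, and
$$k^d\le n^{1/a}.\tag{8}$$
Let $V$ be $3^d$ times the largest observed value of $|f|$. Then $\|g\|_\infty\le V\le3^d\|f\|_\infty$.

We claim that, for every $m\ge1$ with $f\in C^m$,
$$\|f-g\|_\infty\le2E_m,\qquad V\nu^{-r}\le E_m.\tag{9}$$

If $m\le r$, then $rq\ge\nu/6$, so (7) gives
$$\|f-g\|_\infty\le2\cdot3^d(18/\nu)^m\|f\|_{C^m}\le 2E_m.$$
The second inequality in (9) follows from $\nu^{-r}\le\nu^{-m}$.

If $m>r$, then $\nu<(3dm)^a$. Hence $E_m\ge3^d\|f\|_{C^m}$, and both inequalities follow from the bound on $V$.

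### 4.3 The algorithm

If $V=0$, then $g=0$, and we return $\tilde L=0$ and the uniform distribution.

Otherwise put $H=1+b+\lceil\log_2(2dk^2)\rceil$, and choose $b=O(r\log n)$ so that
$$(2H+1)2^{-b}\le\nu^{-r}.$$
Take the cells as level 1 in Lemma 9. For a cube $C$, compute $\lambda(C)$ by applying Lemma 10 to the rescaled restriction of $g/V$ to $C$. By Markov's inequality, $g$ oscillates by at most $V2^{-b}$ on cubes of level $H$. So Lemma 9 applies with $\delta=V2^{-b}$.

Let $\tilde P$ be the resulting law, and put
$$\tilde L=\log\Big(q^{-d}\sum_{\text{cells }C}e^{\lambda(C)}\Big).$$
By (9), both $|\tilde L-L_g|$ and $D_{\log}(\tilde P,P_g)$ are at most $E_m$. Directly from the definitions,
$$|L_f-L_g|\le\|f-g\|_\infty,\qquad D_{\log}(P_f,P_g)\le2\|f-g\|_\infty.$$
Together with (9), these give the error bounds of Theorem 1.

Preprocessing computes the polynomial and the number $\lambda(C)$ on each of at most $n$ cells, and stores the cumulative weights. A draw or a density evaluation needs one search among the cells and at most $2^dH$ further calls to Lemma 10. By (8), the work per cell and per draw is
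$$(k^d+b)^{O(1)}\le(n^{1/a}\log n)^{O(1)}.$$
This is $O_\varepsilon(n^\varepsilon)$ for a suitable $a=O(1/\varepsilon)$. The algorithm never uses $m$ or $\|f\|_{C^m}$. ∎

### 4.4 Robust importance weights

We can now obtain bounded importance weights, as sought in [1], with no assumption on the modes.

**Corollary 11.** Suppose $E_m\le1/8$ for some $m$. Let $\tilde\pi$ be the density of $\tilde P$, and put $W=e^{f-\tilde L}/\tilde\pi$.

(a) Draw $X\sim\tilde P$ and accept it with probability $W(X)/e$. This produces an exact sample from $P_f$ after at most $e^2$ trials on average.

(b) For independent $X_1,\dots,X_N\sim\tilde P$, the estimator $\tilde L+\log\big(\frac1N\sum_l W(X_l)\big)$ of $L_f$ has root mean square error at most $44E_m/\sqrt N$.

*Proof.* Theorem 1 gives $|\log W|\le8E_m\le1$, which proves (a). For (b), note that $\mathbb EW=e^{L_f-\tilde L}$ and $|W-1|\le16E_m$. Finally, $\log$ is $e$-Lipschitz on $[e^{-1},\infty)$. ∎

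For example, let $f=-\beta\Phi+\log\pi_0$, where $\Phi,\log\pi_0\in C^m$ are fixed and $\beta\to\infty$. Then $n$ of order $\beta^{d/m}$ meets the hypothesis. If both functions are $C^\infty$, exact posterior sampling therefore costs $\beta^{o(1)}$ operations in total, whatever the set of minimisers of $\Phi$.

## 5. Volumes: proof of Theorem 3

An affine change of variables reduces the box to $[0,1]^d$. In this section, "short" and "moderate" refer to $\ell=(rk)^d+F+\tau+b$.

**One inequality.** Let $g\ne0$ have degree at most $rk$ and short coefficients. Rescale it by a short positive factor so that $|g|\le1/2$ on the cube. By the coefficient bound in the proof of Lemma 10, $1/\|g\|_\infty$ is moderate.

The Remez inequality of Brudnyi and Ganzburg [22] states that, on the cube,
$$\operatorname{vol}\{|g|\le\eta\}\le4d\,(\eta/\|g\|_\infty)^{1/(rk)}.$$
Given $b'=\ell^{O(1)}$, we can thus choose a short $\eta\in(0,1/2]$ for which this volume is at most $2^{-b'}$.

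Put $\Lambda=2^{b'}/\eta$ and
$$\psi(x)=\frac\Lambda{\sqrt\pi}\int_0^1e^{-\Lambda^2(g(x)-t)^2}dt\in[0,1].$$
This is the probability that a normal variable with mean $g(x)$ and variance $1/(2\Lambda^2)$ lies in $[0,1]$. By Chebyshev's inequality, $|\psi-\mathbf 1_{g>0}|\le2^{-b'}$ wherever $|g|>\eta$.

Now $\int\psi=\Lambda\pi^{-1/2}e^{L_p}$, where $p(x,t)=-\Lambda^2(g(x)-t)^2$. So Theorem 2(a) computes $\operatorname{vol}\{g>0\}$ to within $O(2^{-b'})$ in time $\ell^{O(1)}$. The same then holds for $\int_{[0,1]^d}\operatorname{sign}g$.

**General formulas.** We adapt the sign determination method of Ben-Or, Kozen and Reif [23]. We may assume that the given polynomials $g_1,\dots,g_r$ are nonzero, so their zero sets have measure zero.

Let $\Sigma_l\subset\{\pm1\}^l$ be the set of strict sign vectors attained by $(g_1,\dots,g_l)$ on $\mathbb R^d$. It has $(rk)^{O(d)}$ elements and can be listed in time $((rk)^d+\tau)^{O(1)}$ [24].

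For $I\subset\{1,\dots,l\}$, write $\chi_I(\sigma)=\prod_{j\in I}\sigma_j$. We construct families $\mathcal F_l$ such that the $\chi_I$ with $I\in\mathcal F_l$ form a basis of the functions on $\Sigma_l$. Start with $\mathcal F_0=\{\emptyset\}$. Since $\Sigma_l\subset\Sigma_{l-1}\times\{\pm1\}$, the functions $\chi_I$ and $\chi_{I\cup\{l\}}$ with $I\in\mathcal F_{l-1}$ span the functions on $\Sigma_l$. Gaussian elimination extracts a basis from them.

For $\sigma\in\Sigma_r$, let $v_\sigma$ be the volume of the part of the cube with sign vector $\sigma$. Then
$$\sum_{\sigma\in\Sigma_r}\chi_I(\sigma)\,v_\sigma=\int_{[0,1]^d}\operatorname{sign}\Big(\prod_{j\in I}g_j\Big)\,dx\qquad(I\in\mathcal F_r).$$
The matrix of this system is invertible, has entries $\pm1$, and has size $(rk)^{O(d)}$. Its inverse is therefore moderate.

Each product on the right has degree at most $rk$ and short coefficients. So the first part of the proof gives the right sides to $\ell^{O(1)}$ digits. We solve the system and add the $v_\sigma$ over those $\sigma$ that satisfy the formula. ∎
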